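\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem1}{Theorem 1}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{theorem3}{Theorem 3}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Mink}{\mathbb{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\tn}{\widetilde{\nabla}}
\newcommand{\Sy}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Sharp rigidity for unbounded MOTS]{Sharp rigidity for unbounded marginally outer trapped surfaces}
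\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study unbounded marginally outer trapped surfaces (MOTS) in three-dimensional asymptotically flat initial data sets satisfying the dominant energy condition. We first show that every complete, unbounded, stable immersed MOTS is a proper flat plane. We then determine exactly which mass aspects at spatial infinity force data containing such a surface to be a slice of Minkowski spacetime. This removes properness and embeddedness from a theorem of Carlotto and replaces its asymptotic hypothesis by a sharp one. Finally, with no assumption beyond asymptotic flatness, we prove that the exterior of an unbounded weakly outermost MOTS embeds in Minkowski spacetime. This is a spacetime counterpart of the Chodosh--Eichmair theorem on area-minimizing surfaces.
\end{abstract}

\maketitle

\section{Introduction}

In an initial data set $(M,g,k)$ for the Einstein equations, the boundary of a trapped region is modelled by a stable marginally outer trapped surface. When $M$ describes an isolated system, one would like to know whether such a surface can reach infinity. Carlotto \cite{Car2} gave the following answer in dimension three: if the data satisfy the dominant energy condition (DEC), are in \textsl{boosted harmonic asymptotics}, and contain a complete, non-compact, \textsl{properly embedded} stable MOTS, then they form a space-like slice of the Minkowski spacetime $\Mink$. Some condition at infinity is needed, because Carlotto and Schoen \cite{CS} constructed data of positive mass that are Euclidean outside a cone. Mao and Tao \cite{MT} showed that such data can even decay like $1/|x|$.

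In this article we remove the hypothesis on the surface, find the sharp form of the hypothesis on the data, and describe what survives when the latter is dropped. All surfaces are two-sided, and definitions are collected in Section \ref{sec:def}.

\begin{theorem1}
Let $(M,g,k)$ be a three-dimensional initial data set, asymptotically flat of order $q\in(1/2,1)$ and satisfying the DEC. Let $\varphi:\Sigma\to M$ be a complete, stable, immersed MOTS with unbounded image. Then:
\begin{enumerate}
\item $\varphi$ is proper, $\Sigma$ is isometric to the Euclidean plane, and $\chi=0$, $\mu+J(\nu)=0$ on $\Sigma$.
\item Outside a compact set, $\varphi$ is an embedding into one end of $M$. After a rotation of the chart, its image there is a graph $x^3=u(x')$ over the exterior of a disc, with $u=O_3(|x'|^{1-q})$.
\item If $k=0$, then $\varphi$ is an embedding.
\end{enumerate}
\end{theorem1}

To our knowledge this is new even for minimal surfaces. In that case properly embedded surfaces were treated in \cite{Car1}, while Carlotto, Chodosh and Eichmair \cite[Theorems 1.3--1.5]{CCE} treated immersions that are proper or do not cross themselves. We get properness by comparing the intrinsic area bound that stability provides \cite{BC} with the expansion of area along the gradient flow of $|x|^2$.

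We say that an end has \textsl{mass aspect} $a:\Sph\to\R$ if, with $r=|x|$ and $\omega=x/r$,
\begin{equation}\label{eq:aspect}
g_{ij}=\delta_{ij}+r^{-1}h^0_{ij}(\omega)+o(r^{-1}),\qquad a(\omega)=\tfrac12 h^0_{ij}(\omega)\omega^i\omega^j,
\end{equation}
where $h^0$ is continuous. The expansion is only required in $\mathcal{C}^0$. The mean of $a$ is the ADM energy. We call $a$ \textsl{rigid} if either its mean is zero, or there is no great circle on which $a$ agrees with a linear function $v\cdot\omega$, $v\in\R^3$.

\begin{theorem2}
Let $(M,g,k)$ and $\varphi:\Sigma\to M$ be as in Theorem 1, and suppose that the end reached by $\Sigma$ has a mass aspect $a$.
\begin{enumerate}
\item The function $a$ is linear on the great circle to which $\Sigma$ is asymptotic.
\item If $a$ is rigid, then $(M,g,k)$ is a space-like slice of $\Mink$, and $\varphi$ is an embedding onto the intersection of this slice with a null hyperplane.
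\end{enumerate}
Conversely:
\begin{enumerate}
\item[(3)] Every $a\in\mathcal{C}^\infty(\Sph)$ of positive mean that is not rigid is the mass aspect of asymptotically flat data on $\R^3$ that satisfy the DEC, contain a complete, properly embedded, stable MOTS diffeomorphic to a plane, and do not embed in $\Mink$.
\end{enumerate}
\end{theorem2}

A negative mean is excluded by the positive mass theorem, so Theorem 2 settles every smooth mass aspect. In boosted harmonic asymptotics $a$ is either positive or identically zero, hence rigid. Thus part (2) contains the theorem of \cite{Car2}. Part (1) also removes the no-crossing hypothesis from the non-existence theorem of \cite{CCE} for unbounded stable minimal immersions in asymptotically Schwarzschild manifolds; see Remark \ref{rem:bdry}.

For general asymptotics stability is therefore not enough. When $k=0$, Schoen conjectured, and Chodosh and Eichmair proved \cite[Theorem 1.6]{CCE}, that an unbounded \textsl{area-minimizing} boundary exists only in flat $\R^3$. MOTS do not minimize a functional, and in rigidity theorems for compact MOTS the usual substitute is to be \textsl{weakly outermost}; see \cite{EGM}. For unbounded surfaces we impose this only against compact modifications (Definition \ref{def:cap}).

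\begin{theorem3}
Let $(M,g,k)$ be a three-dimensional asymptotically flat initial data set satisfying the DEC. Let $\Sigma$ be a connected, non-compact, properly embedded MOTS which bounds a closed region $M_+$, with its normal $\nu$ pointing into $M_+$. The following are equivalent:
\begin{enumerate}
\item $\Sigma$ is weakly outermost.
\item $(M_+,g,k)$ embeds in $\Mink$ as a space-like hypersurface, in such a way that $\Sigma$ lies in a null hyperplane generated by its outward null normal.
\end{enumerate}
In this case $M_+\cong\R^2\times[0,\infty)$ is foliated by flat MOTS. If in addition $(\Sigma,-\nu)$ is weakly outermost in the time-reversed data $(M,g,-k)$, then all of $(M,g,k)$ is a space-like slice of $\Mink$.
\end{theorem3}

In particular such a $\Sigma$ is never outermost in the strict sense: its exterior contains either an outer trapped modification of $\Sigma$ or other complete MOTS. The examples of \cite{CS} show that (1) alone does not force the other side to be Minkowskian.

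The proof attaches a mass $\m$ to $M_+$. If $\m>0$ we build an outer trapped surface far out in the end, in the spirit of the barriers in \cite{SY,EHLS}. If $\m\le0$ we use Witten's method \cite{Wit} with the boundary condition of \cite{GHHP}. Positive mass theorems for half-spaces, under other conditions on the boundary, appear in \cite{ABL,ALM,Chai}.

Two points are left open. We do not know whether $\varphi$ must be injective in Theorem 1 when $k\neq0$. Also, the examples in Theorem 2(3) contain matter, so we do not claim that classification within the class of vacuum data.

\section{Definitions and notations}\label{sec:def}

All objects are smooth unless stated otherwise. We write $x=(x',x^3)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The notation $f=O_j(r^m)$ means $|\partial^if|\le Cr^{m-i}$ for $0\le i\le j$. When used as indices, $a,b$ range over $\{1,2\}$. We fix a cut-off function $\Xi\in\mathcal{C}^\infty_c(-1,1)$ equal to $1$ on $[-1/2,1/2]$.

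\subsection{Initial data sets}

An initial data set consists of a complete, connected Riemannian $3$-manifold $(M,g)$ and a symmetric $2$-tensor $k$. We set
\[
\mu=\tfrac12\left(R_g+(\tr k)^2-|k|^2\right),\qquad J=\dv\left(k-(\tr k)g\right).
\]
The DEC is the inequality $\mu\ge|J|$.

\begin{definition}
The data are \textsl{asymptotically flat} of order $q>1/2$ if $\mu,J\in L^1$ and the complement of a compact set consists of finitely many ends, each with a chart onto the exterior of a ball in which $g-\delta=O_2(r^{-q})$ and $k=O_1(r^{-1-q})$.
\end{definition}

Since $q$ can be decreased, we always take $q<1$. We extend $r$ to a positive smooth function on $M$. The ADM energy of an end is
\[
E=\frac1{16\pi}\lim_{s\to\infty}\int_{\{r=s\}}(\partial_ig_{ij}-\partial_jg_{ii})\omega^j .
\]
We use the following part of the positive mass theorem; see \cite[Theorem 1.1]{HKK} for these decay conditions.

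\begin{theorem}\label{thm:pmt}
If asymptotically flat data satisfy the DEC, then $E\ge0$ in each end. If $E=0$ in some end, then $(M,g)$ embeds isometrically in $\Mink$ with second fundamental form $k$.
\end{theorem}

On the Lorentzian bundle $\R\upsilon\oplus TM$, where $\upsilon$ is a unit time-like vector orthogonal to $TM$, the data define the metric connection
\[
D_YZ=\nabla_YZ+k(Y,Z)\upsilon,\qquad D_Y\upsilon=k(Y,\cdot)^\sharp .
\]
For a slice of a spacetime this is the ambient connection.

\subsection{The mass aspect}

The function $a$ in \eqref{eq:aspect} corresponds to the leading coefficient of the Beig--Schmidt expansion \cite{BS}. The change of chart $x\mapsto x+v\log r$ changes it by a linear function, which does not affect whether it is rigid.

\begin{lemma}\label{lem:mean}
The mean of $a$ over $\Sph$ equals $E$.
\end{lemma}

\begin{proof}
Let $h=g-\delta$ and let $\tau$ be its trace on the coordinate spheres. After discarding a tangential divergence, the flux integral defining $E$ at radius $r$ is
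\[
\frac1{16\pi}\int_{\Sph}\left(2rh_{rr}-r\partial_r(r\tau)\right)d\omega .
\]
Average this over $[r_0,s]$ with respect to $dr/r$ and let $s\to\infty$. Since $r\tau$ is bounded and $rh_{rr}\to2a$, the claim follows.
\end{proof}

Boosted harmonic asymptotics \cite{Car2} is a special case of \eqref{eq:aspect}, with
\[
h^0=\mathcal{K}\Big(\sum_l\zeta_l^2\omega_l^2\Big)^{-1/2}\operatorname{diag}(\beta_1^2,\beta_2^2,\beta_3^2),\qquad \mathcal{K}\ge0,\quad\beta_l,\zeta_l>0 .
\]
Here $a\equiv0$ or $a>0$, and a linear function is never positive on a whole great circle.

\subsection{Marginally outer trapped surfaces}

Let $\Sigma$ be a connected immersed surface with unit normal $\nu$, second fundamental form $A=\nabla\nu$, mean curvature $H=\tr A$ and Gauss curvature $K$. Put
\[
\chi=A+k|_\Sigma,\qquad\theta=\tr\chi,\qquad Q=\mu+J(\nu)+\tfrac12|\chi|^2,
\]
and let $V$ be the tangential part of $k(\nu,\cdot)^\sharp$. The DEC gives $Q\ge\frac12|\chi|^2$. For $Y$ tangent to $\Sigma$,
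\begin{equation}\label{eq:null}
D_Y(\upsilon+\nu)=\chi(Y,\cdot)^\sharp+\langle V,Y\rangle(\upsilon+\nu).
\end{equation}
The surface is a MOTS if $\theta=0$. The first variation of $\theta$ in the direction $\phi\nu$ is then \cite{AMS,EHLS}
\[
\mathcal{L}\phi=-\Delta\phi+2\langle V,\nabla\phi\rangle+(K-Q+\dv V-|V|^2)\phi .
\]
A MOTS is \textsl{stable} if the principal Dirichlet eigenvalue of $\mathcal{L}$ is non-negative on every smooth relatively compact domain $\Omega$.

We recall the argument of Galloway and Schoen \cite{GS}. Let $\Sigma$ be stable, let $\phi>0$ be the principal eigenfunction on $\Omega$, and put $Y_\Omega=V-\nabla\log\phi$. Then
$0\le\mathcal{L}\phi/\phi=\dv Y_\Omega-|Y_\Omega|^2+K-Q$. Multiplying by $\zeta^2$, with $\zeta$ Lipschitz and compactly supported in $\Omega$, gives
\begin{equation}\label{eq:stab}
\int_\Sigma|\nabla\zeta+\zeta Y_\Omega|^2+Q\zeta^2\le\int_\Sigma|\nabla\zeta|^2+K\zeta^2 .
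\end{equation}
In particular $-\Delta+K-Q\ge0$. We shall apply the following result of B\'erard and Castillon, whose method goes back to Pogorelov.

\begin{theorem}[{\cite[Theorem 1.2]{BC}}]\label{thm:BC}
Let $\Sigma$ be a complete, non-compact, orientable surface on which $-\Delta+K-Q\ge0$ for a function $Q\ge0$. Then $Q\in L^1$, the surface is a plane or a cylinder, and its intrinsic balls satisfy
$\Theta:=\limsup_{s\to\infty}s^{-2}|B_s|<\infty$. If $\Sigma$ is a cylinder, then $\Theta=0$.
\end{theorem}

\begin{definition}\label{def:cap}
Let $\Sigma=\partial M_+$ be as in Theorem 3. A \textsl{cap} is a compact embedded surface $S\subset M_+$ that meets $\Sigma$ transversally and exactly along $\partial S\ne\emptyset$, and that together with a compact domain of $\Sigma$ forms the boundary of an open set $W\subset M_+$. Its normal points out of $W$. We call $\Sigma$ \textsl{weakly outermost} if no cap has $\theta<0$ everywhere.
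\end{definition}

\section{The structure of unbounded stable MOTS}\label{sec:structure}

In this section we prove Theorem 1. We write $r$ for $r\circ\varphi$ and put $\Gamma_s=\{r=s\}\subset\Sigma$.

We may assume that $\Sigma$ is orientable. Indeed, the next two lemmas use stability only through the inequality $-\Delta+K-Q\ge0$, which lifts to covers by \cite[Theorem 1]{FS}. They would show that the orientable double cover of a non-orientable $\Sigma$ is a plane, and a plane has no free involution. Thus Theorem \ref{thm:BC} applies, and $\chi\in L^2(\Sigma)$.

\begin{lemma}\label{lem:decay}
We have $\sup_{\{r\ge s\}}r|A|\to0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
We use point selection as in \cite{ChS}. Suppose that $r_j=r(p_j)\to\infty$ and $r_j|A|(p_j)\ge\e>0$. The closed intrinsic ball of radius $r_j/4$ about $p_j$ is compact and lies in $\{r\ge r_j/2\}$. On it, let $p_j'$ maximize $(r_j/4-\dist(p_j,\cdot))|A|$, and put $\lambda_j=|A|(p_j')\ge\e/r_j$.

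Dilate by $\lambda_j$ about $\varphi(p_j')$. Then $|A|(p_j')=1$, and $|A|\le2$ on the intrinsic ball of radius $\e/8$ about $p_j'$. Near this ball the dilated metrics tend to $\delta$ in $\mathcal{C}^2$, and the dilated tensors $k$ tend to $0$ in $\mathcal{C}^1$. So a neighbourhood of $p_j'$ is a graph over a disc of fixed size, with bounded $\mathcal{C}^2$ norm. Schauder estimates for the equation $\theta=0$ give a $\mathcal{C}^{2,1/2}$ bound. Hence $|\chi|\ge1/2$ on a smaller disc of fixed size.

Since $\int|\chi|^2$ is scale invariant, $\int_{\{r\ge r_j/2\}}|\chi|^2\ge c>0$ for all large $j$. This contradicts $\chi\in L^2$.
\end{proof}

\begin{lemma}\label{lem:proper}
The surface $\Sigma$ is a plane and $\varphi$ is proper. For large $s$ the set $\{r\le s\}$ is a closed disc. Moreover $|\nabla r|\to1$ at infinity, and $\dist_\Sigma(p_0,\cdot)\le Cr$ for fixed $p_0$.
\end{lemma}

\begin{proof}
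Let $\rho=r^2/2$ and let $\gamma$ be the induced metric. The Hessian of $\rho$ on $\Sigma$ is $\gamma-\nu(\rho)A+O(r^{-q})$. By Lemma \ref{lem:decay} and $H=-\tr_\Sigma k=O(r^{-1-q})$,
\begin{equation}\label{eq:hess}
\nabla^2\rho=\gamma+o(1),\qquad\Delta\rho=2+O(r^{-q}),\qquad|\nabla r|^2\le1+O(r^{-q}).
\end{equation}
Given $\e\in(0,1/4]$, choose $R$ so large that $Z=\{r\le R\}$ is non-empty and $\nabla^2\rho\ge(1-\e)\gamma$ outside $Z$. Along a shortest geodesic from $Z$ to a point outside $Z$ we have $\rho'(0)\ge0$ and $\rho''\ge1-\e$. Integration gives, outside $Z$,
\begin{equation}\label{eq:grad}
|\nabla\rho|^2\ge(1-\e)(r^2-R^2),\qquad(1-\e)\dist(Z,\cdot)^2\le r^2 .
\end{equation}
As $\e$ is arbitrary, $|\nabla r|\to1$ uniformly as $r\to\infty$. Now fix $\e=1/4$ and a corresponding $R$, so that $|\nabla r|^2\ge1/2$ on $\{r\ge2R\}$.

Consider the flow of $\nabla\rho$, starting in $\mathcal{A}=\{2R\le r\le4R\}$. Along it $\dot r=r|\nabla r|^2$. Thus $r\ge2Re^{t/2}$, and $\int r^{-q}dt$ is uniformly bounded. By \eqref{eq:hess} it follows that $r\le Ce^t$. So the flow exists for all $t\ge0$ and moves points a distance at most $Ce^t$. Its Jacobian $\exp\int\Delta\rho\,dt$ is at least $ce^{2t}$. The constants $c,C$ do not depend on the starting point. For compact $\mathcal{A}'\subset\mathcal{A}$ we obtain
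\[
ce^{2t}|\mathcal{A}'|\le\big|B_{C(\mathcal{A}')+Ce^t}(p_0)\big| .
\]
Letting $t\to\infty$ and then exhausting $\mathcal{A}$, we find $|\mathcal{A}|\le c^{-1}C^2\Theta<\infty$.

Since $\Sigma$ is connected and unbounded, $|\mathcal{A}|>0$. Hence $\Theta>0$ and $\Sigma$ is a plane. Since $A$ is bounded on $\mathcal{A}$, each point of $\Gamma_{3R}$ is the centre of an intrinsic disc in $\mathcal{A}$ of fixed radius and with area bounded below. Hence $\Gamma_{3R}$ is compact.

The flow of $\nabla r/|\nabla r|^2$ identifies $\{r\ge3R\}$ with $\Gamma_{3R}\times[3R,\infty)$, a finite union of closed half-cylinders. A plane has one end, so there is exactly one half-cylinder, and its complement is a relatively compact disc. This proves properness. The distance bound follows from \eqref{eq:grad}.
\end{proof}

\begin{lemma}\label{lem:flat}
We have $K=Q=0$ and $|\Gamma_s|/s\to2\pi$. Moreover, some positive multiple of $\upsilon+\nu$ is $D$-parallel along $\Sigma$.
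\end{lemma}

\begin{proof}
The Gauss equation gives $|K|\le C(r^{-2-q}+|\chi|^2)$. By the distance bound and quadratic area growth, $K\in L^1$. Quadratic area growth also provides logarithmic cut-off functions $0\le\zeta_j\le1$, eventually equal to $1$ on each compact set, with $\int|\nabla\zeta_j|^2\to0$. Thus \eqref{eq:stab} gives $0\le\int Q\le\int K$.

By \eqref{eq:hess} and $|\nabla r|\to1$, the geodesic curvature of $\Gamma_s$ is $(1+o(1))/s$. The Gauss--Bonnet theorem yields
\[
\int_\Sigma K=2\pi-\lim_{s\to\infty}|\Gamma_s|/s .
\]
By Lemma \ref{lem:decay}, the curvature of $\varphi(\Gamma_s)$ as a closed curve in Euclidean space is also $(1+o(1))/s$. By Fenchel's theorem the limit above is at least $2\pi$. Hence it equals $2\pi$, and $Q=0$, $\int K=0$.

Test \eqref{eq:stab} with $\zeta_j+t\zeta$, where $\zeta$ has compact support, and let $j\to\infty$. This gives $2t\int K\zeta+O(t^2)\ge0$ for all $t\in\R$. So $K=0$.

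Now \eqref{eq:stab} implies $\|\zeta_jY_\Omega\|_{L^2}\le2\|\nabla\zeta_j\|_{L^2}$ whenever $\Omega$ contains the support of $\zeta_j$. Hence $V$ is an $L^2_{loc}$ limit of gradients, so $V^\flat$ is closed. On the plane $\Sigma$ we can write $V=\nabla f$. Since $\chi=0$, \eqref{eq:null} shows that $e^{-f}(\upsilon+\nu)$ is parallel.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Part (1) is contained in the lemmas.

Since $A=-k|_\Sigma$, the Euclidean second fundamental form of the end of $\Sigma$ is $O(r^{-1-q})$. The annulus $\{s\le r\le2s\}$ has diameter $O(s)$, so the Euclidean normal $\nu_0$ oscillates by $O(s^{-q})$ on it. Summing over dyadic annuli and rotating the chart, we get $\nu_0=e_3+O(r^{-q})$. Since $|\nabla r|\to1$, we have $x\cdot\nu_0=o(r)$, and so $x^3=o(r)$.

Projection to the $x'$-plane is therefore a proper local diffeomorphism on the end of $\Sigma$. Over the exterior of a large disc it is a covering of some degree $d$, and $|\Gamma_s|/s\to2\pi d$. Hence $d=1$, and the end is a graph with $u=O_2(|x'|^{1-q})$. The equation $A=-k|_\Sigma$ expresses $\partial^2u$ linearly in $\partial g$ and $k$, with coefficients smooth in $g$ and $\partial u$. Differentiating it gives $\partial^3u=O(|x'|^{-2-q})$. This proves (2).

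If $k=0$, then $\varphi$ is totally geodesic. Suppose $\varphi(p)=\varphi(p')$. The two tangent planes share a unit vector. The corresponding straight rays in $\Sigma$, from $p$ and from $p'$, map to the same parametrized geodesic of $M$. By (2) the rays eventually coincide, so $p=p'$.
\end{proof}

\section{The mass aspect and embedding in Minkowski spacetime}\label{sec:aspect}

We begin with the rigidity statements of Theorem 2.

\begin{proof}[Proof of Theorem 2, parts (1) and (2)]
In the coordinates $x'$, write the metric of the end of $\Sigma$ as $\delta+p$. By Theorem 1, \eqref{eq:aspect} and $2q>1$,
\[
p=O_2(|x'|^{-q}),\qquad p=p^0+o(|x'|^{-1}),\qquad p^0_{ab}:=|x'|^{-1}h^0_{ab}(x'/|x'|,0).
\]
Let $Lp=\partial_a\partial_bp_{ab}-\Delta p_{aa}$ be the linearized scalar curvature. Since $K=0$,
\[
|Lp|\le C(|p||\partial^2p|+|\partial p|^2)\le C|x'|^{-2-2q}.
\]
The tensors $p_\lambda(x')=\lambda p(\lambda x')$ converge locally uniformly to $p^0$ on $\R^2\setminus\{0\}$ as $\lambda\to\infty$, and $Lp_\lambda=O(\lambda^{1-2q})$ there. Hence $Lp^0=0$ in the sense of distributions. In polar coordinates $(r,\vartheta)$, with $\tau$ the unit angular vector,
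\[
Lp=-r^{-2}\partial_\vartheta^2p_{rr}+r^{-1}\partial_rp_{rr}-r^{-1}\partial_r^2(rp_{\tau\tau})+2r^{-2}\partial_\vartheta\partial_r(rp_{r\tau}).
\]
For $p^0$ the last two terms vanish by homogeneity, and $p^0_{rr}=2a/r$. So $\partial_\vartheta^2a+a=0$ on the equator, which proves (1).

If $a$ is rigid, (1) forces its mean to vanish. By Lemma \ref{lem:mean} and Theorem \ref{thm:pmt}, $M$ is a complete space-like hypersurface of $\Mink$. Projection to a constant-time hyperplane does not decrease lengths, so $M$ is an entire graph. In particular it meets each null line at most once.

By Lemma \ref{lem:flat}, $\Sigma$ is orthogonal to a constant null vector, so it lies in a null hyperplane. Projection along the generators of this hyperplane is a local isometry from the complete surface $\Sigma$ to a Euclidean plane, hence a bijection. So $\varphi$ is injective and meets every generator. This proves (2).
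\end{proof}

\begin{remark}\label{rem:bdry}
The proofs of Theorem 1 and Theorem 2(1) use the DEC only along $\Sigma$, and they are unchanged if $M$ has a compact boundary. Thus a manifold of non-negative scalar curvature that is asymptotic to Schwarzschild with mass $m>0$, so that $a\equiv m$, admits no unbounded complete stable minimal immersion at all.
\end{remark}

We turn to the examples. Write $z=x^3$ and $\Pi=\{z=0\}$. Let $\Sy^m$ be the class of smooth tensors on $\R^3$ with $|\partial^jf|\le C_j\langle x\rangle^{m-j}$ for all $j$. The linearized constraints at $(\delta,0)$ are
\[
\mu'(h)=\tfrac12\dv\dv(h-(\tr h)\delta),\qquad J'(\kappa)=\dv(\kappa-(\tr\kappa)\delta).
\]
Put $T=2\omega\otimes\omega-\delta$ and $\omega\odot W=\omega\otimes W+W\otimes\omega$. Leading terms proportional to $T$ were used by Beig and \'O Murchadha \cite{BO} and by Huang \cite{Hu}. For a function $p(r,\omega)$ and a field $W(r,\omega)$ orthogonal to $\omega$, direct differentiation gives
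\begin{equation}\label{eq:div}
\dv(p\,\omega\otimes\omega+\omega\odot W)=\big(r^{-2}\partial_r(r^2p)+r^{-1}\dv_{\Sph}W\big)\omega+r^{-3}\partial_r(r^3W).
\end{equation}
Consequently, for functions $m(r,\omega)$, $b(r)$ and a vector field $Y$ on $\Sph$,
\begin{equation}\label{eq:mu}
\mu'\Big(\frac{2m}rT\Big)=\frac2{r^2}\partial_r^2(rm),\qquad
\mu'(b\,\omega\odot Y)=\Big(\frac{b'}r+\frac{2b}{r^2}\Big)\dv_{\Sph}Y .
\end{equation}

\begin{lemma}\label{lem:jet}
Suppose $g=\delta$ at the points of $\Pi$. Let $j\in\{0,1\}$, let $f,p,W_1,W_2$ be functions of $x'$, and write $\Xi=\Xi(z/\langle x'\rangle)$. Add $\Xi z^{j+2}f\delta_{ab}$ to $g_{ab}$, add $\Xi z^{j+1}p\,\delta_{ab}$ to $k_{ab}$, and add $\Xi z^{j+1}W_a$ to $k_{a3}=k_{3a}$. Then $g,\partial g,k$ are unchanged on $\Pi$, while $(\mu,J_a,J_3)$ changes by
\[
(j+1)z^j\big(-(j+2)f,\;W_a,\;-2p\big)+O(z^{j+1}).
\]
The same formula holds for the linearized constraints.
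\end{lemma}

\begin{proof}
The changes in $g$, $\partial g$ and $k$ are $O(z^{j+1})$, and $g-\delta=O(z)$. Modulo $O(z^{j+1})$, only the terms of $\mu'$ and $J'$ in which every derivative falls on the power of $z$ contribute.
\end{proof}

Applying the lemma with $j=0$ and then $j=1$, we can prescribe $(\mu,J)$ modulo $O(z^2)$.

\begin{proof}[Proof of Theorem 2, part (3)]
Let $E>0$ be the mean of $a$. We may rotate $a$. We may also subtract a linear function, since a change of chart $x\mapsto x+v\log r$ restores it at the end. So we assume that $a=0$ on the equator $\{\omega_3=0\}$ and, subtracting a multiple of $\omega_3$, that $a$ has mean $E$ on each hemisphere. Then
\[
a=3E\omega_3^2+a_1,
\]
where $a_1$ vanishes on the equator and has integral zero on each hemisphere.

\smallskip\noindent\textsl{Step 1: the linearized metric.}
Let $\beta(r)=c\,r^4(1+r^2)^{-11/4}$, with $c>0$ chosen so that $\int_0^\infty\beta=1$, and put $\xi_0(r)=r^{-1}\int_0^r\int_0^s\beta$. Then $\xi_0/r^5$ is a smooth function of $r^2$, and $\xi_0=1+O(r^{-1/2})$ at infinity. The tensor $h_0=6E\omega_3^2\xi_0T/r$ belongs to $\Sy^{-1}$ and is $O(z^2)$ along $\Pi$. By \eqref{eq:mu}, $\mu'(h_0)=6Ec\,z^2\langle x\rangle^{-11/2}$.

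There is a vector field $Y$ on $\Sph$ with $\dv_{\Sph}Y=a_1$ and $Y=O(\omega_3^2)$. To find it, first solve near the equator by integrating along meridians from the equator, and cut off. The remaining error has compact support and integral zero in each open hemisphere, so it is the divergence of a field with compact support there.

Let $\xi_1(r)$ be $0$ for $r\le1$ and $1$ for $r\ge2$, and put
\[
h=h_0+\frac{2a_1\xi_1}rT-2\xi_1'\,\omega\odot Y .
\]
By \eqref{eq:mu}, the contributions of the last two terms to $\mu'$ cancel. So $h\in\Sy^{-1}$ satisfies
\begin{equation}\label{eq:h}
\mu'(h)=6Ec\,z^2\langle x\rangle^{-11/2},\qquad h=\frac{2a}rT+O(r^{-3/2}).
\end{equation}
On $\Pi$ we have $h=0$ and $\partial_zh=2\xi_1a_2T/r^2$, where $a_2=e_3\cdot\nabla_{\Sph}a_1$.

\smallskip\noindent\textsl{Step 2: the linearized second fundamental form.}
Let $\kappa_1=-\xi_1a_2T/r^2$. By \eqref{eq:div}, $J'(\kappa_1)=-2\xi_1'a_2\,\omega/r^2$, which has compact support in $\R^3\setminus\{0\}$. Lemma \ref{lem:jet} provides $\kappa_2$, with compact support in $\R^3\setminus\{0\}$ and vanishing on $\Pi$, such that $\mathbf{j}=J'(\kappa_1+\kappa_2)$ is $O(z^2)$. Let $\mathbf{j}^\top$ be the part of $\mathbf{j}$ orthogonal to $\omega$, and define along rays
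\[
W=-r^{-3}\int_0^rs^3\,\mathbf{j}^\top ds,\qquad p=-r^{-2}\int_0^r\big(s^2\,\mathbf{j}\cdot\omega+s\dv_{\Sph}W\big)ds .
\]
Define $\kappa_3$ by $\kappa_3-(\tr\kappa_3)\delta=p\,\omega\otimes\omega+\omega\odot W$. Then $\kappa_3\in\Sy^{-2}$, and $J'(\kappa_3)=-\mathbf{j}$ by \eqref{eq:div}. Also $W=O(z^2)$ and $p=O(z)$, so $\kappa_3=0$ on $\Pi$. Hence $\kappa=\kappa_1+\kappa_2+\kappa_3\in\Sy^{-2}$ satisfies
\begin{equation}\label{eq:kappa}
J'(\kappa)=0\ \text{ on }\R^3,\qquad\kappa_{ab}=-\tfrac12\partial_zh_{ab},\quad\kappa_{a3}=0\ \text{ on }\Pi .
\end{equation}

\smallskip\noindent\textsl{Step 3: the nonlinear terms.}
For small $\e>0$, the data $(\delta+\e h,\e\kappa)$ have $(\mu,J)=(\e\mu'(h),0)+\e^2\mathbf{e}$, with $\mathbf{e}$ bounded in $\Sy^{-4}$ uniformly in $\e$. Apply Lemma \ref{lem:jet} twice to make $\mathbf{e}$ and $\partial_z\mathbf{e}$ vanish on $\Pi$. The corrections to $g$ and $k$ are $O(\e^2)$ in $\Sy^{-2}$ and $\Sy^{-3}$ respectively, so the new $\mathbf{e}$ is still bounded in $\Sy^{-4}$. Taylor's theorem gives $|\mathbf{e}|\le Cz^2\langle x\rangle^{-6}$. By \eqref{eq:h}, for small $\e$ the corrected data satisfy
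\[
\mu-|J|\ge z^2\big(6Ec\,\e\langle x\rangle^{-11/2}-C\e^2\langle x\rangle^{-6}\big)\ge0,
\]
with strict positivity off $\Pi$. Also $\mu,J=O(r^{-7/2})$ are integrable.

On $\Pi$ we have $g=\delta$ and $\mu=J=0$, and \eqref{eq:kappa} gives $\chi=0$ and $V=0$. So $\Pi$ is a MOTS with $\mathcal{L}=-\Delta$, and it is stable. The mass aspect is $\e a$, and dilating the data by $1/\e$ makes it $a$. The data are not vacuum, so they do not embed in $\Mink$.
\end{proof}

\section{Rigidity of weakly outermost MOTS}\label{sec:outer}

In this section we prove Theorem 3. Let $\Sigma=\partial M_+$ be as in its statement.

\begin{lemma}\label{lem:wo}
If $\Sigma$ is weakly outermost, then it is stable.
\end{lemma}

\begin{proof}
Suppose that a principal eigenfunction $\phi>0$ on a domain $\Omega$ has eigenvalue $\lambda<0$. Let $\zeta\in\mathcal{C}^\infty(\overline\Omega)$ equal $1-C\dist(\partial\Omega,\cdot)^2$ near $\partial\Omega$, with $C$ so large that $\mathcal{L}\zeta>0$ near $\partial\Omega$. For small $\e>0$ the function $\phi_\e=\phi-\e\zeta$ satisfies $\mathcal{L}\phi_\e<0$ on $\overline\Omega$. By the Hopf lemma, $\{\phi_\e\ge0\}$ is a compact subdomain of $\Omega$, and $\nabla\phi_\e\neq0$ on its boundary. For small $t>0$, the normal graph of $t\phi_\e$ over this subdomain is a cap with $\theta<0$.
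\end{proof}

Assume for now only that $\Sigma$ is stable. Theorem 1 describes its end as a graph. Replace the coordinate $x^3$ by $x^3-\Xi(x^3/|x'|)u(x')$. Since $u=O_3(|x'|^{1-q})$, the new chart is again asymptotically flat of order $q$. So we may assume that, far out in this end,
\[
\Sigma=\{x^3=0\},\qquad M_+=\{x^3\ge0\}.
\]
Let $\nu$ also denote the upward unit normal of the planes $\{x^3=t\}$, and let $f(x',t)$ be their null expansion $\theta$. Then $f=O_1(r^{-1-q})$, and $f(x',0)=0$ for large $|x'|$. For $|x'|\ge t$ we integrate $\partial_3f$ from $\Sigma$, and for $|x'|\le t$ we use the bound on $f$ itself. For large $t$ this gives
\begin{equation}\label{eq:f}
|f(x',t)|\le Ct\,(t+|x'|)^{-2-q}.
\end{equation}

\subsection{The mass of the outer region}

We assume that $M_+$ is orientable, hence spin; the other case is excluded at the end. Its spinor bundle is Hermitian of rank two. We normalize Clifford multiplication so that $\sigma(Y)$ is self-adjoint and $\sigma(Y)^2=|Y|^2$. In an orthonormal frame, with $\sigma_i=\sigma(e_i)$, put
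\[
\tn_i=\nabla_i+\tfrac12k_{ij}\sigma_j,\qquad\Dir=\sigma_i\tn_i=\sigma_i\nabla_i+\tfrac12\tr k,\qquad X_\psi=\langle\sigma_i\psi,\psi\rangle e_i .
\]
In rank two, $|X_\psi|=|\psi|^2$. Witten's identity states that the field $B_i=\re\langle\tn_i\psi-\sigma_i\Dir\psi,\psi\rangle$ satisfies
\begin{equation}\label{eq:witten}
\dv B=\mathcal{E}(\psi):=|\tn\psi|^2-|\Dir\psi|^2+\tfrac12\big(\mu|\psi|^2+J(X_\psi)\big).
\end{equation}
It is the Lichnerowicz formula plus the divergence of $\frac12(k-(\tr k)g)(X_\psi,\cdot)$. The last term is non-negative by the DEC.

Suppose $\sigma(\nu)\psi=\psi$ along a surface with normal $\nu$. Differentiating tangentially gives $(1-\sigma(\nu))\nabla_a\psi=A_{ab}\sigma_b\psi$. Since $\sigma_a\psi$ lies in the $(-1)$-eigenspace of $\sigma(\nu)$, we obtain
\begin{equation}\label{eq:bdry}
B(\nu)=-\re\langle\tn_a\psi,\sigma_a\psi\rangle=-\tfrac12\theta|\psi|^2 .
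\end{equation}

In the half-space end, trivialize the spinor bundle by orthonormalizing the coordinate frame. Take a constant unit spinor fixed by $\sigma_3$, project it to the $(+1)$-eigenspace of $\sigma(\nu)$, and normalize it. Multiply by a cut-off function equal to $1$ near infinity and extend by zero to $M_+$. The resulting spinor $\psi_0$ satisfies $\sigma(\nu)\psi_0=\psi_0$ and $\tn\psi_0=O(r^{-1-q})\in L^2$. Define
\[
\m=\int_{M_+}\mathcal{E}(\psi_0).
\]
Integrate \eqref{eq:witten} over the slab $0\le x^3\le t$. The flux through $\{|x'|=R\}$ is $O(tR^{-q})$ and disappears as $R\to\infty$. By \eqref{eq:bdry} the flux through $\Sigma$ is zero, and the flux through the top is $-\frac12\int f\,dA_g$. By \eqref{eq:f}, replacing $dA_g$ by $dx'$ costs $O(t^{1-2q})$. Hence
\begin{equation}\label{eq:I}
I(t):=\int_{\R^2}f(x',t)\,dx'\longrightarrow-2\m\qquad\text{as }t\to\infty .
\end{equation}

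\subsection{Positive mass produces a trapped cap}

\begin{lemma}\label{lem:cap}
If $\m>0$, there is a cap with $\theta<0$.
\end{lemma}

\begin{proof}
Let $t$ be large; constants below do not depend on $t$. Put $p=q/2$, $\varrho=t+|x'|$, and
\[
b_t(x')=c\,t^p(t^2+|x'|^2)^{-1-p/2},
\]
with $c$ chosen so that $\int_{\R^2}b_t=1$. We solve
\begin{equation}\label{eq:poisson}
\Delta w=f(\cdot,t)+\m b_t\qquad\text{on }\R^2 .
\end{equation}
Let $G(y)$ be $t^{1+q}$ times the right-hand side at $x'=ty$. The part of $G$ coming from $f$, and its gradient, are $O(\langle y\rangle^{-2-q})$. The other part is $O_1(\langle y\rangle^{-2-p})$. By interpolation,
\[
|G(y)|+\langle y\rangle^p[G]_{\mathcal{C}^{0,p}(B_{\langle y\rangle/2}(y))}\le C\langle y\rangle^{-2-p}.
\]
The potential $\widehat w=\frac1{2\pi}\log|\cdot|*G$ therefore satisfies $\widehat w=\frac1{2\pi}(\int G)\log\langle y\rangle+O(1)$. Scaled Schauder estimates give $|\partial^j\widehat w|\le C\langle y\rangle^{-j}$ for $j=1,2$. So $w(x')=t^{1-q}\widehat w(x'/t)$ solves \eqref{eq:poisson}, and
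\begin{equation}\label{eq:w}
|w|\le Ct^{1-q}\log(2\varrho/t),\qquad\varrho|\partial w|+\varrho^2|\partial^2w|\le Ct^{1-q}.
\end{equation}
By \eqref{eq:I}, the right-hand side of \eqref{eq:poisson} has integral $I(t)+\m<0$. Hence $w\to-\infty$ as $|x'|\to\infty$.

Let $v=t+w$. We have $v\ge t/2$ for $|x'|\le t$. Hence $r\ge\varrho/4$ on the graph of $v$ and between this graph and $\{x^3=t\}$. With respect to the upward normal, the graph has
\[
\theta=-\Delta w+f(x',v)+O\big((\varrho^{-q}+|\partial w|^2)|\partial^2w|+\varrho^{-1-q}|\partial w|\big).
\]
Also $|f(x',v)-f(x',t)|\le C\varrho^{-2-q}|w|$. Using \eqref{eq:poisson} and \eqref{eq:w}, we get
\[
\theta\le-\m b_t+Ct^{1-q}\varrho^{-2-q}\log(2\varrho/t)\le(-\m+Ct^{1-2q})\,b_t .
\]
This is negative everywhere for large $t$, because $q>1/2$.

The set $\{v\ge-1\}$ is compact. So we can add a small constant to $v$ to make $0$ a regular value, keeping $\theta<0$ over $\{v\ge0\}$. The graph over $\{v\ge0\}$ is the required cap.
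\end{proof}

\subsection{Non-positive mass forces flatness}

\begin{lemma}\label{lem:spinor}
If $\m\le0$, there is a $D$-parallel null field $\ell=N\upsilon+X$ on $M_+$, with $N>0$, such that $X=N\nu$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be the space of smooth, compactly supported spinors on $M_+$ with $\sigma(\nu)\xi=\xi$ on $\Sigma$. We claim that $\Dir\mathcal{C}$ is dense in $L^2$.

Let $\eta\in L^2$ be orthogonal to $\Dir\mathcal{C}$. Denote by $\tn^-,\Dir^-$ the operators of $(M,g,-k)$. The formal adjoint of $\Dir$ is $-\Dir^-$, so $\eta$ is a weak solution of
\[
\Dir^-\eta=0\ \text{ in }M_+,\qquad\sigma(-\nu)\eta=\eta\ \text{ on }\Sigma .
\]
The involution $\sigma(\nu)$ anticommutes with the tangential symbols $\sigma(\nu)\sigma_a$, so this is a local elliptic boundary condition. For such conditions weak solutions are smooth up to the boundary \cite{BB,BaC}; this is a local statement.

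The data $(M,g,-k)$ satisfy the DEC, and $(\Sigma,-\nu)$ is a MOTS in them. Let $\zeta_R$ be compactly supported cut-offs, equal to $1$ on $\{r\le R\}$, with $|\nabla\zeta_R|\le C/R$. Then \eqref{eq:witten} and \eqref{eq:bdry} give, in $L^2$ norms,
\[
\|\tn^-(\zeta_R\eta)\|\le\|\Dir^-(\zeta_R\eta)\|\le CR^{-1}\|\eta\| .
\]
So $\tn^-\eta=0$. Any two points of $M_+$ are joined by a path on which $\int|k|\le C$. Hence $|\eta|$ is either identically zero or bounded away from zero. As $\eta\in L^2$, it vanishes. This proves the claim.

Choose $\xi_j\in\mathcal{C}$ with $\Dir(\psi_0+\xi_j)\to0$ in $L^2$. By \eqref{eq:witten} and \eqref{eq:bdry}, $\int\mathcal{E}(\psi_0+\xi_j)=\m$. Therefore
\[
\|\tn(\psi_0+\xi_j)\|^2\le\m+\|\Dir(\psi_0+\xi_j)\|^2,
\]
and the left-hand side tends to zero.

Let $U=\{r\ge R,\ x^3\ge0\}$ with $R$ large. Hardy's inequality along rays, with the term involving $k$ absorbed, gives $\|\xi/r\|_{L^2(U)}\le C\|\tn\xi\|_{L^2(U)}$ for $\xi\in\mathcal{C}$. So $\xi_j/r$ converges in $L^2(U)$. By the Poincar\'e inequality for $\tn$ on compact connected domains meeting $U$, the sequence $\xi_j$ converges in $H^1_{loc}(M_+)$.

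The limit $\psi$ of $\psi_0+\xi_j$ satisfies $\tn\psi=0$, and $\sigma(\nu)\psi=\psi$ on $\Sigma$. It is non-zero, because $(\psi-\psi_0)/r\in L^2(U)$ while $\psi_0/r\notin L^2(U)$. Set $N=|\psi|^2$ and $X=X_\psi$. Then $|X|=N>0$, $X=N\nu$ on $\Sigma$, and
\begin{equation}\label{eq:par}
\nabla X^\flat=-Nk,\qquad dN=-k(X,\cdot).
\end{equation}
These equations say that $D\ell=0$.
\end{proof}

The next lemma is a half-space version of the fact that asymptotically flat plane-fronted waves in $3+1$ dimensions are trivial. As in \cite{BeC,HZ}, it ends with a Liouville argument on the wave fronts.

\begin{lemma}\label{lem:wave}
Suppose that $M_+$ carries a field $\ell$ as in Lemma \ref{lem:spinor}. Then $M_+\cong\Sigma\times[0,\infty)$ is foliated by flat MOTS, $D$ is flat on $M_+$, and statement (2) of Theorem 3 holds.
\end{lemma}

\begin{proof}
\textsl{The foliation.} By \eqref{eq:par}, $X^\flat$ is closed and $|\nabla\log N|\le|k|$. So $N$ is bounded above and away from zero. The field $X/N^2$ is bounded and points inward along $\Sigma$. Its flow defines an injective local diffeomorphism $\Psi:\Sigma\times[0,\infty)\to M_+$. If $s$ is the flow parameter, then $\Psi^*X^\flat=ds$, since the flow preserves $X^\flat$.

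Consider a path of finite length that lies in the image of $\Psi$, except perhaps for its endpoint. Along it $s$ is bounded, since $|ds|=N$. So the initial points of the corresponding flow lines stay in a compact subset of $\Sigma$, and the endpoint also lies in the image. As $M_+$ is connected, $\Psi$ is onto.

The level sets of $s$ are properly embedded and non-compact, with normal $\nu=X/N$. By \eqref{eq:par} they have $\chi=0$. The lapse $1/N$ is then a positive solution of $\mathcal{L}\phi=0$ on each of them, so they are stable. By Theorem 1, each leaf is a Euclidean plane on which $\mu+J(\nu)=0$. By the DEC, $J$ vanishes on vectors tangent to the leaves.

\smallskip\noindent\textsl{The curvature.} Let $\mathcal{R}$ be the curvature of $D$, a $2$-form on $M_+$ with values in $\Lambda^2(\R\upsilon\oplus TM)$. By the Gauss and Codazzi formulas, its restriction to four vectors of $TM$ has the symmetries of a Riemann tensor, with scalar curvature $2\mu$. Moreover $J(Y)=\pm\sum_i\mathcal{R}(e_i,Y,e_i,\upsilon)$, the sign depending only on conventions. Since $\ell$ is parallel, $\mathcal{R}(\cdot,\cdot,\cdot,\upsilon)=-\mathcal{R}(\cdot,\cdot,\cdot,\nu)$.

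Let $e_1,e_2$ be a Euclidean coordinate frame on a leaf. From $K=0$ and $A=-k$ we get $\mathcal{R}(e_1,e_2,e_1,e_2)=0$. From $J(e_a)=0$ we get $\mathcal{R}(e_1,e_2,e_a,\nu)=0$. So $\mathcal{R}(e_1,e_2,\cdot,\cdot)=0$, and by pair symmetry $\mathcal{R}(\cdot,\cdot,e_1,e_2)=0$. It follows that
\[
\mathcal{R}=ds\wedge\beta,\qquad\beta(e_b)=\sum_aF_{ab}\,\ell\wedge e_a,\qquad F_{ab}=\pm N^{-2}\mathcal{R}(\nu,e_a,\nu,e_b).
\]
The matrix $F$ is symmetric, and $\tr F=\pm\mu/N^2$ does not change sign. If $y$ denotes Euclidean coordinates on the leaf, Lemma \ref{lem:proper} gives $F=O(|y|^{-2-q})$.

Along the leaf, $D_{e_b}e_a=k_{ab}(\upsilon+\nu)$, so $\ell\wedge e_a$ is parallel. The Bianchi identity $ds\wedge d^D\beta=0$ therefore reads $\partial_1F_{a2}=\partial_2F_{a1}$. Hence $F=\partial^2G$ for a function $G$ on $\R^2$.

On the circle $|y|=R$, the gradient of $G$ differs from a constant vector by $O(R^{-1-q})$. Thus $\int_{|y|\le R}\Delta G=O(R^{-q})$. Since $\Delta G$ has a sign, $G$ is harmonic. The entries of $F$ are then harmonic and tend to zero, so $F=0$. Hence $D$ is flat.

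\smallskip\noindent\textsl{The embedding.} As $M_+$ is simply connected, a parallel frame identifies each fibre of $\R\upsilon\oplus TM$ with $\Mink$. The inclusion of $TM$ becomes an $\Mink$-valued $1$-form, which is closed because $k$ is symmetric. Its primitive $\Phi:M_+\to\Mink$ is an isometric immersion with normal $\upsilon$ and second fundamental form $k$. After a translation, $\langle\ell,\Phi\rangle=s$.

So the leaves map into distinct parallel null hyperplanes. As in Section \ref{sec:aspect}, each leaf projects bijectively along $\ell$ onto a plane. Hence $\Phi$ followed by projection along $\ell$ is a diffeomorphism onto a half-space of $\Mink/\R\ell$, and $\Phi$ is an embedding.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Assume (1). Then $\Sigma$ is stable by Lemma \ref{lem:wo}, and $\m\le0$ by Lemma \ref{lem:cap}. Lemmas \ref{lem:spinor} and \ref{lem:wave} give (2) and the foliation.

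If $M_+$ were not orientable, the same argument would apply to its orientable double cover. There we take $\psi_0$ supported in one lift of the half-space end, and impose the boundary condition on both lifts of the plane $\Sigma$. The flow $\Psi$ from one lift would be onto. This is impossible, since $X$ points inward along the other lift.

Assume (2). The constant null generator is a field $\ell$ as in Lemma \ref{lem:wave}. So $M_+\cong\R^2\times[0,\infty)$ is foliated by the MOTS $\{s=\mathrm{const}\}$, and the region $W$ of any cap $S$ is bounded. The maximum of $s$ on $\overline W$ is attained at an interior point of $S$. There $S$ touches a leaf from inside, with the same normal, so $\theta\ge0$ at that point. This proves (1).

If (1) also holds for $(\Sigma,-\nu)$ in $(M,g,-k)$, then $M$ is a union of two half-spaces and $D$ is flat on both. As above, $M$ immerses in $\Mink$ with second fundamental form $k$. Being complete, it is an entire graph.
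\end{proof}

\begin{remark}
For $k=0$ the same proof recovers the Chodosh--Eichmair theorem for a connected area-minimizing boundary $\Sigma$. Extend $\nu$ smoothly to $M_+$, keeping its values on $\Sigma$ and far out in the half-space end. Compare $\Sigma$ with the graph of $t\zeta_j$, where the $\zeta_j$ are logarithmic cut-offs on $\R^2$. By the divergence theorem, the change of area is the integral of $\dv\nu$ over the region between the two surfaces, plus $O(t^2\int|\nabla\zeta_j|^2)$; here we take $M$ to have one end. As $j\to\infty$ this tends to $-2\m t+o(t)$, by \eqref{eq:f} and \eqref{eq:I}. So $\m\le0$ on each side of $\Sigma$, and Lemmas \ref{lem:spinor} and \ref{lem:wave} show that $g$ is flat.
\end{remark}

\end{document}
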